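# Rational maps have no wandering sets of positive area in their Julia sets

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

This paper concerns the ergodic theory of area on the Julia set $J$ of a rational map $f$ of degree $d\geq 2$. When $J$ has positive area, as in [BC] and [AL], normalized area is a conformal measure of exponent two. It is only quasi-invariant, and unless $J$ is the whole sphere almost every orbit in $J$ converges to the postcritical set ([L1], [Mc]). So the Poincaré recurrence theorem is not available. We prove that a form of recurrence holds nevertheless, with no hypothesis on $f$.

A measurable set $E$ is *wandering* if $f^a(E)\cap f^b(E)$ has zero area whenever $0\le a<b$. The iterates are not required to be injective on $E$.

**Theorem 1.** *Let $f$ be any rational map of degree at least two. Then every wandering subset of $J$ has zero area.*

The proof also bounds the number of ergodic components, outside one explicit set. A set $X$ is *invariant* if $X=f^{-1}(X)$. An *ergodic component* is an invariant set of positive area which is not the union of two disjoint such sets.

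Say that a disc $B$ of radius $\rho$ *returns $\varepsilon$-closely* if there are $a<b$ and a holomorphic map $\gamma:B\to 2B$ such that:

- $f^a$ and $f^b$ are injective on the doubled disc $2B$;
- $f^a\circ\gamma=f^b$;
- $\gamma$ moves points by at most $\varepsilon\rho$.

Thus $f^{b-a}$ is close to the identity on $f^a(B)$. A point $x$ is *resonant* if there are discs of radii $\rho_i\to0$, centered at distance $O(\rho_i)$ from $x$, which return $\varepsilon_i$-closely with $\varepsilon_i\to 0$.

**Theorem 2.** *Let $f$ be any rational map of degree at least two, with $m$ distinct critical points in $J$. Then, up to a set of zero area, the non-resonant points of $J$ lie in at most $m$ ergodic components.*

Theorem 1 was proved by Sullivan [S, Theorem 2] for sets on which all iterates are injective. His proof uses quasiconformal deformations, which cannot be pushed forward once orbits merge. Recently Petersen [Pe] used the hyperbolic area method of Ye [Y] to show that the nested little Julia sets of an infinitely renormalizable quadratic polynomial intersect in a set of zero area. Lim [Li] then showed that wandering continua in the Julia sets of polynomials and finite type entire maps have zero area. He reduces this to the injective case, and asks whether the same holds for rational maps. Theorem 1 answers his question.

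**Corollary 3.** *A wandering continuum in the Julia set of a rational map has zero area. In particular, so does every component of $J$ which is not eventually periodic.*

Theorem 1 is false for $e^z$, see [L2]. It can be restated as a recurrence theorem.

**Corollary 4.** *Let $E\subset J$ be measurable. For almost every $x\in E$ there are arbitrarily large $k$ such that $f^{n+k}(x)\in f^n(E)$ for some $n$.*

Indeed, the points of $E$ for which no $k\ge N$ works form a wandering set for $f^N$.

Theorem 2 is related to the question of Lyubich [L3] whether there are at most $2d-2$ ergodic components. The model is the work of Blokh and Lyubich [BL] on interval maps. Prado [Pr] proved ergodicity of conformal measures for several classes of unimodal polynomials, using puzzles and a priori bounds. A bound by the number of critical points, for non-renormalizable box mappings, is in [CDKS]. Theorem 2 reduces Lyubich's question to the resonant set. We do not bound the number of components there, and we do not treat other exponents.

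As in [Pr], the plan is to carry a density point to a standard neighborhood of a critical point. We have neither puzzles nor a priori bounds. They are replaced by discs which wander for a prescribed time, and by a count of postcritical points.

## 2 Wandering discs and limit maps

Distances, discs, derivatives and areas are spherical. If $B$ is a disc, $\lambda B$ is the concentric disc with $\lambda$ times the radius. The *valence* of a map is the largest number of preimages of a point.

### 2.1 Discs which wander for a finite time

Fix two disjoint cycles of period at least three. Call a set *small* if its diameter is at most $\delta$. Here $\delta=\delta(f)$ is chosen so that every small set misses one of the two cycles, and every disc of radius $\delta$ is mapped into a hemisphere.

For a connected open set $U$ contained in a hemisphere, its *fill* is the union of $U$ and the complementary components lying in that hemisphere. It is simply connected. We write $U_s$ for the fill of $f^s(U)$. If $f^s(U)$ is small, the maximum principle gives $f(U_s)\subset U_{s+1}$.

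**Definition 2.1.** A connected open set $U$ is *$T$-wandering* if:

- $U_0,\dots,U_T$ are small;
- $U_s\cap U_0=\emptyset$ for $1\le s\le T$;
- each critical point belongs to at most one of $U_0,\dots,U_T$.

No critical point in $J$ is periodic. So for each critical point $\omega\in J$ there is a largest $T$-wandering disc centered at $\omega$. We call it $D(\omega)$, and its radius $r(\omega)$. Both depend on $T$.

**Lemma 2.2.** *Let $D$ be a $T$-wandering disc.*

(i) *If $U$ is connected and open, $f^k(U)\subset D$, and $U,\dots,f^k(U)$ are small, then $U$ is $T$-wandering.*

(ii) *No point lies in both $f^{-k}(D)$ and $f^{-k'}(D)$ if $0<k'-k\le T$.*

(iii) *The valence of $f^T$ on $\frac34D$ is bounded in terms of $f$ only.*

**Proof.** (i) The sets $U_s$, $s\le T$, are small, and $f^k(U_s)\subset D_s$. This gives the first two conditions. Let a critical point $\omega$ lie in $U_a\cap U_b$, with $a<b\le T$. If $a\ge k$, then $\omega\in D_{a-k}\cap D_{b-k}$. If $a<k$, then $f^{k-a}(\omega)\in D_0\cap D_{b-a}$. Both are impossible.

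(ii) Otherwise $f^{k'-k}(D)$ meets $D$.

(iii) Cover $\frac34D$ by boundedly many discs $B$ of relative radius $\kappa$. Suppose $D_s$ contains no critical point. By the Schwarz lemma, the diameter of $f^s(B)$ is $O(\kappa)$ times its distance to the critical set. So $f$ is injective on $f^s(B)$ if $\kappa=\kappa(f)$ is small. There are at most $2d-2$ other values of $s$. Hence $f^T$ has valence at most $d^{2d-2}$ on $B$. $\Box$

### 2.2 A counting lemma

Two pairs $(z,r)$ and $(z',r')$, each consisting of a point and a radius, are *neighbors* if $\frac12\le r/r'\le2$ and $\operatorname{dist}(z,z')\le\max(r,r')$.

Let $A$ be a finite set. A pair $(z,r)$ with $Mr\le 1/100$ is *$(M,s)$-split* by $A$ if there are two discs of radius $r/(100M)$, each containing at least $s$ points of $A$, whose centers lie in $B(z,Mr)$ and are at least $r/M$ apart.

The next lemma and its proof are a variant of the lemma of Benjamini and Schramm [BS] on supported points. It plays the role that Gauss–Bonnet plays in [Y].

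**Lemma 2.3.** *A family of $(M,s)$-split pairs, no two of which are neighbors, has at most $c(M)|A|/s$ members.*

**Proof.** Using two stereographic charts, we may work in the plane, and we may assume that the family is finite. In a dyadic grid, call a square *heavy* if it contains at least $s/4$ points of $A$.

For a split pair $(z,r)$, consider the squares of side between $r/(20M)$ and $r/(10M)$. Each of the two discs meets at most four of them, so we find two distinct heavy squares. Their smallest common ancestor has two heavy children. Say that it *captures* the pair if its side is at most $100Mr$.

If the grid is translated at random, each pair is captured with probability at least $1/2$. So for some grid half of the pairs are captured. One square captures a number of pairs bounded in terms of $M$.

Discard the squares smaller than all those used. The minimal heavy squares are then disjoint, so there are at most $4|A|/s$ of them. Hence at most $4|A|/s$ squares have two heavy children. $\Box$

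### 2.3 Limit maps

From now on all objects except $f$ may depend on an index $i\in\mathbb N$, which is suppressed, and $T=i$. To avoid repeated extraction of subsequences, we fix a non-principal ultrafilter on $\mathbb N$. Limits and the symbols $O$, $o$ are taken along it, and assertions are made for a set of indices belonging to it.

*Fixed* means independent of $i$. A set is *tiny* if its diameter tends to zero. An estimate which holds for every sequence of times in an interval holds uniformly on that interval, since we may choose the worst time for each $i$.

A *core* is a disc $\Delta=B(x,\rho)$ meeting $J$, together with a range of times $0\le t\le N$ for which $f^t$ is injective on $2\Delta$ and $f^t(\frac32\Delta)$ is tiny. Put
$$x_t=f^t(x),\qquad \sigma_t=\rho\,\|Df^t(x)\|.$$
The *chart at time $t$* is a stereographic coordinate centered at $x_t$, rescaled so that $\sigma_t$ becomes the unit of length.

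A *bounded disc at time $t$* is a disc $B(x_t,R\sigma_t)$ with $R$ fixed. A point is *visible at time $t$* if it lies in such a disc. We then identify it with its limit position in the chart. A visible critical point belongs to $J$.

For $a\le b$ let $F_{a,b}$ be $f^{b-a}$, read in the charts at times $a$ and $b$. Then $F_{a,b}(0)=0$ and $|F_{a,b}'(0)|=1$. By Koebe's theorem, $F_{a,b}$ is bounded near $0$.

Consider the set of points of $\mathbb C$ having a fixed neighborhood on which $F_{a,b}$ is bounded. Let $\Omega_{a,b}$ be the component of this set containing $0$. On it, $F_{a,b}$ converges to a non-constant holomorphic function $\varphi_{a,b}$.

A single step $F_{t,t+1}$ always converges to a polynomial. This polynomial is affine, unless a critical point $\omega$ is visible at time $t$, in which case it has the form $\alpha(z-\omega)^k+\beta$.

We use Cartwright's theorem [H, Chapter 2]: *holomorphic functions on a domain which have uniformly bounded valence, and are uniformly bounded on some open subset, are locally uniformly bounded.*

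**Lemma 2.4.** *Let $a\le h\le b$.*

(i) *Compact subsets of $\Omega_{a,b}$ have tiny images at all times between $a$ and $b$. The domain $\Omega_{a,b}$ is simply connected, $\Omega_{a,b}\subset\Omega_{a,h}$, and $\varphi_{a,h}(\Omega_{a,b})\subset\Omega_{h,b}$.*

(ii) *A domain containing $0$ on which $f^{b-a}$ has bounded valence and small image is contained in $\Omega_{a,b}$.*

(iii) *Let $U\Subset\Omega_{a,b}$ be connected, and let $h<b$. If $f$ is not injective on the image of $U$ at time $h$, then a critical point lies in $\Omega_{h,b}$.*

**Proof.** Part (ii) is Cartwright's theorem.

For (i), let $U\Subset\Omega_{a,b}$ be a domain containing $0$. Its image at time $b$ is tiny, so it misses one of the two cycles. Then so do the earlier images. By Montel's theorem the iterates form a normal family on $U$. Their limits are constant, because they are constant near $0$. This proves the first assertion.

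Since $\varphi_{a,b}$ is not constant, $F_{a,b}$ has bounded valence on $U$, and hence so does $F_{a,h}$. Now (ii) gives the first inclusion. The second holds because $\varphi_{a,h}$ is open. As all images are tiny, the maximum principle applies inside any Jordan curve in $\Omega_{a,b}$. So this domain is simply connected.

For (iii), two nearby points identified by $f$ differ by a non-trivial rotation about a critical point $\omega$, in a coordinate where $f$ is a power. Their distance is $O(\sigma_h)$, so $\omega$ is visible at time $h$.

An arc joining the two points in the image of $U$ is mapped to a loop which surrounds $f(\omega)$ or passes through it. So $f(\omega)$ lies in the simply connected domain $\Omega_{h+1,b}$. The preimage of this domain under $\alpha(z-\omega)^k+\beta$ is connected and contains $0$. Hence it lies in $\Omega_{h,b}$. $\Box$

The next two lemmas relate the size of the core to the discs $D(\omega)$.

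**Lemma 2.5.** *Suppose that a critical point lies in $\Omega_{h,b}$ and that $(b-h)/T\to\infty$. Then for some $h'\in[h,b]$ a critical point $\omega$ lies in $\Omega_{h',b}$ and satisfies $\sigma_{h'}=O(r(\omega))$.*

**Proof.** Take a disc $U\Subset\Omega_{h,b}$ centered at the given critical point, such that $\varphi'_{h,b}$ has no other zero in $\overline U$. Then $F_{h,b}$ has boundedly many critical points in $U$, counted with multiplicity, and they converge to the center.

By the chain rule, the image of $U$ contains a critical point of $f$ at only boundedly many times in $[h,b)$. One of these times is $h$. So one of them, say $h'$, is followed by $T$ times at which the image contains no critical point. Let $\omega$ be the critical point met at time $h'$. It lies in $\Omega_{h',b}$.

There are fixed $c,C>0$ with the following properties for $1\le s\le T$:

- the image of $U$ at time $h'+s$ contains $B(f^s(\omega),c\sigma_{h'+s})$;
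- for $\kappa\le c$, the map $f^s$ sends $B_\kappa=B(\omega,\kappa\sigma_{h'})$ into $B(f^s(\omega),C\kappa\sigma_{h'+s})$.

For small fixed $\kappa$, these filled images of $B_\kappa$ are therefore small and contain no critical point. Moreover $\operatorname{dist}(f^s(\omega),\omega)\ge c\sigma_{h'+s}$.

Suppose that one of the filled images meets $B_\kappa$. Then $\sigma_{h'+s}\le 2\kappa\sigma_{h'}/c$. If $\kappa$ is small, $f^s$ then maps $B_c$ compactly into itself. This is impossible, as $\omega\in J$. So $B_\kappa$ is $T$-wandering. $\Box$

**Lemma 2.6.** *Suppose that $b-a=O(T)$ and that all bounded discs at time $b$ are $T$-wandering. Then $\Omega_{a,b}=\mathbb C$, and all bounded discs at time $a$ are $T$-wandering.*

**Proof.** There is a $T$-wandering disc $D$ centered at $x_b$ whose radius divided by $\sigma_b$ tends to infinity. Let $W_t$ be the component of $f^{-(b-t)}(D)$ containing $x_t$. By Lemma 2.2(ii), $W_t$ contains a critical point for only boundedly many $t\in[a,b)$.

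We go backwards in time. Suppose that $\Omega_{t,b}=\mathbb C$, so that bounded discs at time $t$ lie in $W_t$. If $W_{t'},\dots,W_{t-1}$ contain no critical point, these discs pull back univalently to time $t'$. The inverse branches omit one of the two cycles, so the theorems of Montel and Koebe apply. Their limit is univalent on $\mathbb C$, hence affine, and so $\Omega_{t',b}=\mathbb C$.

We may also go back by any single step, since it converges to a polynomial. Boundedly many moves of these two kinds bring us to time $a$. The last assertion follows from Lemmas 2.4(i) and 2.2(i). $\Box$

## 3 Density estimates

Let $E\subset J$ be a fixed measurable set, and put $X_k=f^k(E)$. A disc is *filled* by $X_k$ if the density of $X_k$ in it tends to one. Here $k$ may depend on $i$. In this section we assume:

**(S)** There is no sequence of discs, with radii bounded below, in which the density of some $X_k$ tends to one.

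For $y\in J$ let $\tau(y,\rho)$ be the first time $t$ at which $f^t$ is not injective on $B(y,\rho)$.

**Lemma 3.1.** (i) *If $2\Delta$ is filled by $X_k$ and $f^N$ is injective on $2\Delta$, then $\Delta$ is a core up to time $N$.*

(ii) *If $y$ is a density point of $X_k$ and is not precritical, then $\tau(y,\rho/2)-\tau(y,\rho)$ is unbounded as $\rho\to0$.*

**Proof.** (i) Let $1\le t\le N$. Since $f$ is injective on $f^{t-1}(2\Delta)$, this set omits a preimage of each of three fixed regular values. So the maps $f^{t-1}$, and hence the maps $f^t$, form a normal family on $2\Delta$ after rescaling the domain. A non-constant limit would give a disc of definite size filled by $X_{k+t}$, contrary to (S).

(ii) Suppose that the differences are at most $S$. Put $t=\tau(y,\rho)-1$. By (i), the image of $B(y,\rho/2)$ at time $t$ is tiny as $\rho\to0$. It stays tiny for $2dS$ more steps.

The numbers $\tau(y,2^{-j}\rho)$ increase to infinity with $j$, by steps of at most $S$. So $f$ fails to be injective on at least $2d-1$ of these tiny images. Two of the failures occur near the same critical point. Letting $\rho\to0$, we find a periodic critical point in $J$, which is impossible. $\Box$

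**Definition 3.2.** Let $y$ be a point and $\rho_0>0$. A *disc of the frame $(y,\rho_0)$* is a disc $B(y',\rho)$ with $\rho=O(\rho_0)$ and $\operatorname{dist}(y,y')=O(\rho)$. We call $(y,\rho_0)$ a *frame of level $k$* if:

- **(F1)** every disc of the frame is filled by $X_k$;
- **(F2)** $y$ is a density point of $X_k$ and is not precritical;
- **(F3)** $\tau(y,\rho_0)=O(T)$, and $B(y,\rho_0)$ is not $T$-wandering;
- **(F4)** no disc of the frame returns $o(1)$-closely.

A disc $B$ of the frame is *$S$-tame at time $n$* if, for every fixed $R$, the first iterate which is not injective on $RB$ has order at least $n-O(S)$. The constant may depend on $R$.

Let $\Delta$ be a disc of a frame of level $k$, used as a core. Call a time $t$ *regular* if for every $a\le t$:

- **(a)** the set $\Omega_{a,t}\setminus\varphi_{0,a}(\Omega_{0,t})$ is polar;
- **(b)** either $\Omega_{a,t}=\mathbb C$, or $\varphi_{a,t}$ has infinite valence.

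Polar sets have zero area. So (a) and (F1) imply that, at a regular time $t$,

- **(c)** every disc compactly contained in $\Omega_{a,t}$ is filled by $X_{k+a}$.

In particular, all bounded discs at time $t$ are filled by $X_{k+t}$.

**Lemma 3.3.** *Let $\Delta$ be a disc of a frame which is $S$-tame at time $n$, where $S\to\infty$. Suppose that $f^{n+S}$ is injective on $2\Delta$. For every fixed $\varepsilon>0$ there is a set of at least $(1-\varepsilon)S$ times in $[n,n+S]$ such that every sequence of times taken from it is regular.*

**Proof.** Consider the pairs $(x_t,\sigma_t)$ for $n\le t\le n+S$. Each has boundedly many neighbors among them. Otherwise, by compactness of univalent maps, two of the iterates would be $o(1)$-close on $\frac32\Delta$ in a common chart. This would contradict (F4).

For an integer $C$ let $A_C$ be the set of points $f^j(v)$, where $v$ is a critical value and $0\le j\le CS$. It has $O(CS)$ elements. By Lemma 2.3, for each $C$ and $M$ we can fix $s=s(C,M)$ so that at most $2^{-C-M}\varepsilon S$ of the pairs are $(M,s)$-split by $A_C$. Discard all these times, for all $C,M\ge1$.

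Let $t$ be a sequence of remaining times. Let $\Sigma_C\subset\mathbb C$ be the closed set of limit positions of points of $A_C$ in the chart at time $t$. If $\Sigma_C$ had two non-isolated points, then $(x_t,\sigma_t)$ would be $(M,s)$-split for some fixed $M$ and every fixed $s$. So $\Sigma_C$ is countable, and so is $\Sigma=\bigcup_C\Sigma_C$.

*Claim. Let a path in $\Omega_{0,t}$ tend to a finite boundary point $z_*$. Then its image under $\varphi_{0,t}$ does not converge to a point of $\mathbb C\setminus\Sigma$.*

Suppose that it converges to $w\notin\Sigma$. Fix $R>2|z_*|$. By tameness there are a fixed $C$ and a time $n_0\le t$, with $t-n_0\le CS$, such that $f^{n_0}$ is injective on $R\Delta$. By Lemma 3.1(i) and Koebe's theorem, $F_{0,n_0}$ converges near $z_*$.

The critical values of $f^{t-n_0}$ lie in $A_C$. So all inverse branches of $F_{n_0,t}$ are defined on a fixed disc about $w$. Take the branch which follows the tail of the path. It omits one of the two cycles, so by the theorems of Montel and Koebe it converges to a univalent map $\psi$. On the tail we have $\psi\circ\varphi_{0,t}=\varphi_{0,n_0}$.

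Hence $\varphi_{0,n_0}(z_*)=\psi(w)$. It follows that $F_{0,t}=F_{n_0,t}\circ F_{0,n_0}$ is bounded near $z_*$. This contradicts $z_*\in\partial\Omega_{0,t}$, and proves the claim.

We now use standard facts on planar Brownian motion [MP]. Its image under a non-constant holomorphic map is a time-changed Brownian motion. It avoids countable sets and visits every disc at arbitrarily large times. Before leaving a domain, it hits any non-polar closed subset of that domain with positive probability.

Run Brownian motion in $\Omega_{0,t}$ until it exits. Its image under $\varphi_{0,t}$ is almost surely a Brownian motion run for infinite time. If $\Omega_{0,t}=\mathbb C$, this follows from recurrence. Otherwise the exit time is finite, because the domain is simply connected. An image run for finite time would then converge, almost surely to a point outside $\Sigma$. The claim excludes this.

Therefore the image under $\varphi_{0,a}$ cannot stop at a point of $\Omega_{a,t}$. It is a Brownian motion run until it exits $\Omega_{a,t}$. It stays in $\varphi_{0,a}(\Omega_{0,t})$, and (a) follows.

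If $\Omega_{a,t}\ne\mathbb C$, this path converges to a boundary point, while its image under $\varphi_{a,t}$ keeps returning to every disc. But a function of finite valence is proper over a small disc around a regular value with the maximal number of preimages. This proves (b). $\Box$

An *approach* is a triple $(B,h,\omega)$ such that:

- $B$ is a disc of the frame and is $T$-tame at time $h$;
- $f^h$ is injective on $2B$;
- $\omega\in J$ is a critical point, and $f^h(B)\subset\frac12D(\omega)$.

Taking $B$ as the core, we have $\sigma_h=O(r(\omega))$. The approach is a *visit* if $\sigma_h$ and $r(\omega)$ are comparable.

**Proposition 3.4.** *Every frame has a visit.*

**Proof.** Write $\tau(\rho)=\tau(y,\rho)$, and call the numbers $2^{-j}\rho_0$, $j\ge0$, *dyadic radii*.

*Step 1: the first long gap.* Let $S\ge T$. By Lemma 3.1(ii) there is a largest dyadic radius $\rho_S<\rho_0$ with
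$$\tau(\rho_S)-\tau(2\rho_S)>S.$$
Put $n=\tau(2\rho_S)$ and $\Delta=B(y,\rho_S/2)$. Then $f^{n+S}$ is injective on $2\Delta$, while $f^n$ is not injective on $4\Delta$.

Each doubling of the radius between $2\rho_S$ and $\rho_0$ decreases $\tau$ by at most $S$, and $\tau(\rho_0)=O(T)$. Hence:

$$\Delta\text{ is }S\text{-tame at time }n. \tag{1}$$

$$B(y,\rho/2)\text{ is }S\text{-tame at time }\tau(\rho),\text{ for every dyadic }\rho\ge2\rho_S. \tag{2}$$

*Step 2: finding an approach.* Suppose first that $S/T\to\infty$. We show that there are a disc $B$ of the frame with radius comparable to $\rho_S$, a time $h\le n+S$, and a critical point $\omega\in J$, such that
$$f^h\text{ is injective on }2B,\qquad f^h(B)\subset\tfrac12D(\omega),\qquad \omega\text{ is visible at time }h. \tag{3}$$

Use $\Delta$ as the core. Let $U$ be a connected finite union of discs with rational centers and radii, containing $0$. Let $\theta(U)$ be the supremum of the $\theta\in[0,1]$ such that $\overline U\subset\Omega_{0,n+\lfloor\theta S\rfloor}$, or $0$ if there are none.

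By Lemma 3.3, the limits of $(t-n)/S$ over regular times $t$ form a set of full measure in $[0,1]$. Choose a regular time $t'$ whose limit $\theta\in(0,1)$ differs from all of the countably many numbers $\theta(U)$.

The function $\varphi_{0,t'}$ is not injective. If $\Omega_{0,t'}\neq\mathbb C$, this is (b). Otherwise it follows from Hurwitz's theorem, since $f^n$ is not injective on $4\Delta$. So $\varphi_{0,t'}$ is non-injective on some $U\Subset\Omega_{0,t'}$ as above.

By Lemma 2.4(i) we have $\theta(U)\ge\theta$, and therefore $\theta(U)>\theta$. Choose a regular time $t$ whose limit lies in $(\theta,\theta(U))$. Then $U\Subset\Omega_{0,t}$ and $(t-t')/T\to\infty$.

By Lemma 2.4(iii), a critical point lies in $\Omega_{h_0,t}$ for some $h_0<t'$. Lemma 2.5 gives a time $h\le t$ and a critical point $\omega$ in $\Omega_{h,t}$ with $\sigma_h=O(r(\omega))$.

By (a), some point of $\Omega_{0,t}$ at which $\varphi_{0,h}$ is locally injective is mapped into $\frac14D(\omega)$. A small fixed disc about this point satisfies (3).

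Next we pass to bounded $S/T$. Call an index $i$ *$K$-good* if, for $S=KT$, there are $B,h,\omega$ as above with all implied constants at most $K$. Suppose that for every fixed $K$ the $K$-good indices do not belong to the ultrafilter. Then we can choose $K_i\to\infty$ so that $i$ is not $K_i$-good. This contradicts what we have just proved.

So (3) holds with $S=KT$ for some fixed $K$. We keep this $S$. By (1), the triple $(B,h,\omega)$ is an approach.

*Step 3: enlarging an approach.* Assume that the frame has no visit. Let $(B,h,\omega)$ be any approach, and use $B$ as the core. Then $\sigma_h=o(r(\omega))$. So all bounded discs at time $h$ lie in $D(\omega)$, and are $T$-wandering.

For fixed $R$, tameness gives a time $a\le h$, with $h-a=O(T)$, such that $f^a$ is injective on $2RB$. By Lemma 2.6, $\Omega_{a,h}=\mathbb C$. As $R$ is arbitrary,
$$\Omega_{0,h}=\mathbb C.$$
By Lemmas 2.4(i) and 2.2(i), every disc $RB$ is $T$-wandering. In view of (F3), the radius of $B$ is $o(\rho_0)$.Call a dyadic radius $\rho\ge2\rho_S$ *admissible* if the image of $B(y,\rho/2)$ at time $\tau(\rho)-1$ lies in $\frac12D(\omega')$, for some critical point $\omega'\in J$. By (2), each admissible radius gives an approach. We claim:

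> $(*)$ If a dyadic radius $\rho\ge2\rho_S$ is comparable to the radius of $B$, and $\tau(\rho)\le h+1$, then $\rho$ is admissible.

Put $h'=\tau(\rho)-1$. By tameness, $0\le h-h'=O(T)$. At time $h'$ the image of $B(y,\rho)$ lies in a bounded disc, and $f$ is not injective on it. So a critical point $\omega'$ is visible at time $h'$. By Lemma 2.6, all bounded discs at time $h'$ are $T$-wandering. Thus $\sigma_{h'}=o(r(\omega'))$, which proves $(*)$.

Apply this to the approach of Step 2. There $\omega$ is visible at time $h$, and $\varphi_{0,h}$ is entire, so it omits at most one value. Hence $f^{h+1}$ is not injective on some fixed multiple of $B$. By $(*)$, admissible radii exist.

Let $\rho_*$ be the largest one. The corresponding approach has $h=\tau(\rho_*)-1$, and we saw that $\rho_*=o(\rho_0)$. By $(*)$, the radius $2\rho_*$ is admissible. This is a contradiction. $\Box$

**Proposition 3.5.** *Let $(B,h,\omega)$ be a visit in a frame of level $k$. Then there are a core $\Delta\subset B$ of comparable radius and a regular time $t\in(h,h+T]$ such that $\frac34D(\omega)\subset\Omega_{h,t}$. In particular, $\frac12D(\omega)$ is filled by $X_{k+h}$.*

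**Proof.** By Lemma 2.2(iii), $f^T$ has bounded valence on $\frac34D(\omega)$. So $f^{h+T}$ has bounded valence and small image on $B$. By Cartwright's theorem, it converges after normalization to a non-constant function. Hence it is injective on $2\Delta$, for some disc $\Delta$ of comparable radius with $2\Delta\subset B$.

Lemma 3.3, with $n=h$ and $S=T$, gives a regular time $t\in(h,h+T]$. The inclusion follows from Lemma 2.4(ii). Since $\sigma_h$ and $r(\omega)$ are comparable, the last assertion follows from (c). $\Box$

## 4 Proofs of Theorems 1 and 2

Let $x$ be a density point of $E$ which is not precritical. Let $\rho_0\to0$ so slowly that $\tau(x,\rho_0)\le T$, and that some image of $B(x,\rho_0)$ up to time $T$ is not small. Then $(x,\rho_0)$ satisfies (F1), (F2) and (F3) at level $0$. If $x$ is not resonant, it also satisfies (F4).

### 4.1 The non-resonant points

We prove Theorem 2. Suppose that $J$ contains $m+1$ disjoint invariant sets, each containing a set of non-resonant points of positive area.

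Each of them, taken as $E$, satisfies (S). Otherwise it would contain almost all of a disc, and hence almost all of the sphere. That is impossible if $m\ge1$, because of the other sets. It is impossible if $m=0$, because then $J$ is not the sphere.

Thus each of the sets has a frame. By Propositions 3.4 and 3.5, each of them fills $\frac12D(\omega)$ for some critical point $\omega\in J$. These discs depend only on $f$ and $T$. So two of the sets fill the same disc, which is absurd.

Let $Y$ be the grand orbit of the set of non-resonant points of $J$. Every invariant subset of $Y$ of positive area contains a set of non-resonant points of positive area. So $Y$ cannot be divided into $m+1$ invariant sets of positive area. Up to a null set, it is a union of at most $m$ ergodic components. This proves Theorem 2.

### 4.2 Wandering sets

We prove Theorem 1. Suppose that $E\subset J$ is wandering and has positive area. Then
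$$\text{no disc is filled by both }X_a\text{ and }X_b\text{ with }a\ne b. \tag{4}$$

Condition (S) holds. Indeed, the area of $X_k$ tends to zero as $k\to\infty$. And if one $X_k$ contained almost all of a disc, then all later ones with large index would have full area.

Condition (F4) follows from (F1) and (4), because a close return gives a disc filled at two different levels. So there is a frame of level $0$. It remains to produce later frames.

**Lemma 4.1.** *If $(B,h,\omega)$ is a visit in a frame of level $k$, then there is a frame of level greater than $k+h$.*

**Proof.** Take the core $\Delta$ and the regular time $t$ from Proposition 3.5. By (c), all bounded discs at time $t$ are filled by $X_{k+t}$. We show that one of them is not $T$-wandering, and that $f^{2T}$ is not injective on one of them.

If all bounded discs at time $t$ were $T$-wandering, then by Lemma 2.6 so would be all bounded discs at time $h$. Then $2D(\omega)$ would be $T$-wandering, contrary to the definition of $D(\omega)$.

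Now suppose that $f^{2T}$ is injective on all bounded discs at time $t$. After halving $\Delta$, we can follow the core up to time $t'=t+2T$, and $\varphi_{t,t'}$ is affine. No critical point is visible at a time in $[t,t')$. Write $\Omega_a=\Omega_{a,t'}$. For $a\le t$ we have $\Omega_a=\Omega_{a,t}$.

*Claim. No critical point $\omega'$ lies in both $\Omega_a$ and $\Omega_b$ with $h\le a<b<t'$.*

If one does, then $b<t$, so $s=b-a\le T$. There are three cases.

1. The scales $\sigma_a$ and $\sigma_b$ are comparable. By (c), a disc about $\omega'$ is filled by both $X_{k+a}$ and $X_{k+b}$. This contradicts (4).

2. We have $\sigma_b=o(\sigma_a)$. A disc about $\omega'$ of radius comparable to $\sigma_a$ is mapped by $f^s$ to within $O(\sigma_b)$ of $\omega'$, hence compactly into itself. This contradicts $\omega'\in J$.

3. We have $\sigma_a=o(\sigma_b)$. By (a), the set $\varphi_{a,b}(\Omega_a)$ contains a small circle about $\omega'$, since a closed polar set misses almost every such circle. So there is a domain $U\Subset\Omega_a$ containing $\omega'$ whose filled image $U_s$ contains $U$. Then $\omega'\in U_{js}$ whenever $a+js\le t'$. Hence $\omega'$ is visible at some time in $[t,t+T]$, which is false.

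This proves the claim.

By the claim and Lemma 2.4(iii), $f$ is non-injective on at most $2d-2$ images of any domain compactly contained in $\Omega_h$. So $\varphi_{h,t}$ has finite valence. By (b), $\Omega_h=\mathbb C$. By Lemma 2.4(i), it follows that $\Omega_a=\mathbb C$ for all $a\in[h,t']$.

Thus the first $T$ images of $2D(\omega)$ are tiny. By the claim, no critical point lies in two of its filled images. Since $2D(\omega)$ is not $T$-wandering, its filled image at some time $h+s$, with $1\le s\le T$, meets $2D(\omega)$.

If $\sigma_{h+s}=o(\sigma_h)$, then $f^s$ maps $3D(\omega)$ compactly into itself, which is impossible. Otherwise $\omega$ is visible at both times $h$ and $h+s$, contrary to the claim. So $f^{2T}$ is not injective on some bounded disc at time $t$.

Fix $R\ge 1$ such that $B(x_t,R\sigma_t)$ is not $T$-wandering and $f^{2T}$ is not injective on it. By the Hardy–Littlewood maximal inequality, we can choose $y\in B(x_t,\sigma_t)$ such that the density of $X_{k+t}$ in $B(y,\rho)$ tends to one uniformly for $\rho\le\sigma_t$. We can also take $y$ to be a density point of $X_{k+t}$ which is not precritical. Then $(y,2R\sigma_t)$ is a frame of level $k+t>k+h$. $\Box$

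Start from the frame of level $0$, and apply Proposition 3.4 and Lemma 4.1 alternately, $2d-1$ times. By Proposition 3.5 we obtain levels $l_1<\dots<l_{2d-1}$ and critical points $\omega_1,\dots,\omega_{2d-1}$ such that $X_{l_j}$ fills $\frac12D(\omega_j)$.

There are at most $2d-2$ critical points, so two of the $\omega_j$ coincide. This contradicts (4), and Theorem 1 is proved.
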